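\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}

\title[Knotted Willmore minimizers]{Existence of knotted Willmore minimizers and of twistor holomorphic embeddings in four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Sigma$ be a closed connected surface embedded in an oriented Riemannian four-manifold. We show that, for all large $n$, the connected sum of $\Sigma$ with $n$ Veronese projective planes is isotopic to an embedded twistor holomorphic surface. The ambient metric is arbitrary and is not changed. In $\R^4$ it follows that the infimum of the Willmore energy in the isotopy class of this connected sum is $2\pi(\chi+e+n)$, where $\chi$ and $e$ are the Euler characteristic and the Euler normal number of $\Sigma$, and that it is attained. In particular, there are knotted surfaces, and also exotic copies of unknotted surfaces, that minimize the Willmore energy in their whole regular homotopy class.
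\end{abstract}

\maketitle

\section{Introduction}

The Willmore energy of an immersion $f:\Sigma\to\R^4$ of a closed surface is
\[
\W(f)=\frac14\int_\Sigma|H|^2\,d\mu,
\]
with $H$ the trace of the second fundamental form. This paper is about minimizing $\W$ among embedded surfaces of a prescribed knot type.

In $\R^3$ the study of this problem goes back to Langevin and Rosenberg \cite{LR}, who proved that a knotted torus has energy at least $8\pi$, see also \cite{KM}. In $\R^4$ the existence theory has dealt with coarser constraints. Every orientable genus has a minimizer by the work of Simon \cite{Si} and of Bauer and Kuwert \cite{BK}. Li and Yau \cite{LY} showed that the Veronese surface, with energy $6\pi$, is the best projective plane. It is now known to be optimal among all surfaces with non-zero Euler normal number, see \cite{CLW} and also \cite{BeK}. Breuning, Hirsch and M\"ader-Baumdicker \cite{BHM} found a minimizing Klein bottle, and the minimal surfaces of Karpukhin, Kusner, McGrath and Stern \cite{KKMS} lead to minimizers of every non-orientable genus.

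All these minimizers have energy less than $8\pi$. This forces the fundamental group of the complement to be cyclic, see Proposition~\ref{rank}. Above $8\pi$ the limit of a minimizing sequence of embeddings may have double points or branch points. To our knowledge it has been open whether the infimum of $\W$ is attained in any knotted isotopy class in $\R^4$.

Our starting point is a second construction in \cite{BHM}, which avoids minimizing sequences. It is shown there that Wintgen's inequality \cite{Wi}
\[
\W(f)\geq2\pi(\chi+|e|)
\]
also holds for non-orientable surfaces. Here $\chi$ is the Euler characteristic and $e$ the Euler normal number. Up to a reflection, equality means that $f$ is \emph{twistor holomorphic} in the sense of Friedrich \cite{Fr}: its lift to the twistor space is a holomorphic curve. There are many immersed examples \cite{Br,Fr,LS}, but the only closed orientable embedded one is the round sphere. Without orientability there is more room. The Veronese surface is twistor holomorphic, and so are the embedded Klein bottles of energy $8\pi$ constructed in \cite{BHM}.

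We show that every knot type has such a representative once enough cross-caps are added, and that this is true in every ambient space. Let $P\subset\mathbb S^4$ be the Veronese surface with $e=+2$. For a connected surface $\Sigma$ in an oriented four-manifold $X$, we write $\Sigma\sharp nP\subset X$ for the connected sum of the pair $(X,\Sigma)$ with $n$ copies of $(\mathbb S^4,P)$.

\begin{theorem}\label{main}
Let $(X,g)$ be an oriented Riemannian four-manifold and $\Sigma\subset X$ a smooth closed connected embedded surface, orientable or not. Then there is $n_0$ such that, for every $n\geq n_0$, the surface $\Sigma\sharp nP$ is smoothly isotopic to a smooth embedded twistor holomorphic surface $\Sigma_n$. As $n\to\infty$, the surfaces $\Sigma_n$ converge to $\Sigma$ in Hausdorff distance and as varifolds.
\end{theorem}

There is no curvature assumption, so the twistor space need not be a complex manifold. For the Willmore problem we get:

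\begin{theorem}\label{willmore}
Let $\Sigma\subset\R^4$ be a smooth closed connected embedded surface. For all large $n$, the infimum of $\W$ in the isotopy class of $\Sigma\sharp nP$ equals
\[
2\pi\big(\chi(\Sigma)+e(\Sigma)+n\big).
\]
It is attained by a smooth embedding, which also minimizes $\W$ among all immersions in its regular homotopy class.
\end{theorem}

Adding copies of $P$ does not in general undo knotting. Hence a single regular homotopy class can contain minimizers of many isotopy types.

\begin{corollary}\label{knotted}
For every $m$ there is $p_0$ such that the following holds for the non-orientable surface of each genus $p\geq p_0$.
\begin{enumerate}
\item Among its immersions into $\R^4$ with $e=2p$ there are $m$ embedded minimizers of $\W$ whose complements have pairwise non-isomorphic, non-abelian fundamental groups.
\item Among its immersions into $\R^4$ with $e=2p-4$ there are $m$ embedded minimizers of $\W$ that are topologically unknotted in $\mathbb S^4$, but no two of which are smoothly isotopic.
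\end{enumerate}
\end{corollary}

Theorem~\ref{main} is modelled on the theorem of Taubes \cite{Ta} that a closed oriented four-manifold admits an anti-self-dual metric after connected sum with enough copies of $\overline{\C P^2}$. The idea of cancelling an error by many small copies of a model solution is his. It was used for instantons by Donaldson \cite{Do} and for pseudo-holomorphic maps by Gournay \cite{Go}. The choice of $P$ as the model is suggested by \cite[Section~4]{BHM}. There the energy gain in the Bauer--Kuwert connected sum is seen to be unavailable exactly when both summands satisfy the twistor equation of the same sign at the gluing point. Describing small necks by point sources of a linearized equation is familiar from the work of Kapouleas \cite{Ka}.

The paper is organized as follows. In Section~\ref{S2} we write $P$ as a ruled M\"obius band and invert the linearized twistor equation on it. Section~\ref{S3} solves the linear problem on $\Sigma$, with one source in each square of a fine grid. In Section~\ref{S4} we couple the two problems and prove Theorem~\ref{main}. The applications to the Willmore energy are in Section~\ref{S5}.

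\begin{remark}
The number $n_0$ cannot be bounded in terms of $\chi(\Sigma)$ and $e(\Sigma)$, see the end of Section~\ref{S5}. We do not decide whether the infimum is attained for small $n$, in particular for orientable knotted surfaces.
\end{remark}

\section{Twistor holomorphic surfaces and a ruled M\"obius band}\label{S2}

Let $F$ be a $C^2$ immersion of a surface into $(X,g)$ with second fundamental form $A$. Choose local orthonormal frames $E_1,E_2$ of the tangent bundle and $N_1,N_2$ of the normal bundle that together are positively oriented. Define a complex structure $J$ on both bundles by $JE_1=E_2$ and $JN_1=N_2$. Put
\[
A^+(v,v')=\tfrac14\big(A(v,v')-A(Jv,Jv')+JA(Jv,v')+JA(v,Jv')\big).
\]
We write $A^+_g(F)$ or $A^+(F)$ when necessary. Replacing $J$ by $-J$ does not change $A^+$, so no orientation of the surface is needed. We will use three properties.
\begin{enumerate}
\item We have $A^+(Jv,v')=-JA^+(v,v')$. The normal valued symmetric forms with this property make up a real bundle $\E_F$ of rank two. Such a form vanishes if it vanishes on $(v,v)$ for one $v\neq0$.
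\item $A^+$ depends only on the trace free part $A^\circ$. It is therefore unchanged by a conformal change of $g$.
\item In coordinates, $A^+$ is a smooth function of $g\circ F$, $\partial g\circ F$, $dF$ and $d^2F$, and it is affine in $d^2F$.
\end{enumerate}

\begin{definition}
The immersion $F$ is \emph{twistor holomorphic} if $A^+=0$, that is, if $A^\circ_{12}=JA^\circ_{11}$.
\end{definition}

By \cite{Fr}, see also \cite[Section~3]{BHM}, this is equivalent to holomorphicity of the twistor lift. These references use the opposite orientation of $X$. For a closed surface set
\[
\W^+(F)=\int\Big(\tfrac14|H|^2+R^X(E_1,E_2,E_2,E_1)+R^X(E_1,E_2,N_2,N_1)\Big)d\mu.
\]
This is one of the two conformally invariant functionals of Montiel and Urbano \cite{MU}. In $\R^4$ it equals $\W$. We recall the identity behind Wintgen's inequality.

\begin{proposition}\label{wintgen}
Every immersion $F$ of a closed surface satisfies
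\[
\W^+(F)=2\pi(\chi+e)+4\int|A^+(E_1,E_1)|^2\,d\mu.
\]
\end{proposition}

\begin{proof}
The equations of Gauss and Ricci read
\begin{align*}
K&=R^X(E_1,E_2,E_2,E_1)+\tfrac14|H|^2-|A^\circ_{11}|^2-|A^\circ_{12}|^2,\\
K^\perp&=R^X(E_1,E_2,N_2,N_1)+2\langle JA^\circ_{11},A^\circ_{12}\rangle.
\end{align*}
Add them and use $2A^+(E_1,E_1)=A^\circ_{11}+JA^\circ_{12}$, $\int K=2\pi\chi$ and $\int K^\perp=2\pi e$.
\end{proof}

We now introduce the model. Let $\M$ be the quotient of the flat cylinder $\R\times\R/2\pi\Z$ by $(t,\theta)\mapsto(-t,\theta+\pi)$, and let $\M_T=\{|t|\leq T\}$. Put
\[
s=2\sinh t,\qquad \ell=2\cosh t,\qquad \zeta=se^{i\theta}.
\]
The map $\zeta:\M\to\C$ is the real blow-up of the origin. We give $\C^2$ its complex orientation and its euclidean metric $\delta$, and define
\[
V=\iota+v:\M\to\C^2,\qquad\iota=(\zeta,0),\qquad v=(0,e^{-2i\theta}).
\]
The image of $V$ is the closure of the graph of $\bar\zeta/\zeta$.

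\begin{lemma}\label{model}
The map $V$ is a conformal twistor holomorphic immersion with induced metric $\ell^2(dt^2+d\theta^2)$. The surface $V(\M)\cup\{\infty\}\subset\mathbb S^4$ is a M\"obius image of the Veronese surface, and it has $e=2$.
\end{lemma}

\begin{proof}
The vectors
\begin{gather*}
V_t/\ell=(e^{i\theta},0),\qquad V_\theta/\ell=(ise^{i\theta},-2ie^{-2i\theta})/\ell,\\
N_1=(0,e^{-2i\theta}),\qquad N_2=(2ie^{i\theta},ise^{-2i\theta})/\ell
\end{gather*}
are orthonormal. Letting $t\to\infty$ shows that they are positively oriented. Differentiating once more we find $A_{11}=0$, $A_{12}=2\ell^{-2}N_2$ and $A_{22}=-4\ell^{-2}N_1$. Thus $A^\circ_{12}=JA^\circ_{11}$. With $x=e^{t-i\theta}$ we have
\[
\frac{V}{|V|^2}=\Big(\bar x\,\frac{|x|^4-1}{|x|^6+1},\ x^2\,\frac{|x|^2+1}{|x|^6+1}\Big).
\]
By \cite[Proposition~1.3]{BHM} this parametrizes a M\"obius image of the Veronese surface. Its energy is $6\pi$, so Proposition~\ref{wintgen} gives $e=2$ for $V(\M)\cup\{\infty\}$.
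\end{proof}

\begin{lemma}\label{embedding}
If $Y:\M_T\to\C^2$ is $C^1$ and $|dY|\leq\ell/7$ in operator norm, then $V+Y$ is an embedding of $\M_T$.
\end{lemma}

\begin{proof}
Clearly $V+Y$ is an immersion. Represent two points by $(s,\theta)$ and $(s',\theta')$ with $\varphi=|\theta-\theta'|\leq\pi/2$, and let $d$ be the distance of their images under $V$. Then
\[
2\sin\varphi\leq d,\qquad|s|\sin\varphi\leq d,\qquad|s-s'|\leq d+|s|\varphi.
\]
Join the points by changing first $\theta$ and then $s$. This path stays in $\M_T$. Its length in the metric induced by $V$ is at most $(|s|+2)\varphi+|s-s'|\leq(1+\frac32\pi)d\leq6d$. So $d>0$ for distinct points, and the values of $Y$ differ by at most $\frac67d$.
\end{proof}

For an immersion $F$ of a part of $\M$ into $\C^2$ and a metric $\gamma$ we abbreviate $a_\gamma(F)=A^+_\gamma(F)(\partial_t,\partial_t)$. For a normal field $\xi$ along $V$ let
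\[
L_V\xi=\frac{d}{d\lambda}\Big|_{\lambda=0}a_\delta(V+\lambda\xi).
\]
This is again a normal field, because $a_\delta(V)=0$. We identify $\psi_1N_1+\psi_2N_2$ with the function $\psi=\psi_1+i\psi_2$ on the cylinder. Normal fields on $\M$ correspond to the functions with $\psi^*=\psi$, where $\psi^*(t,\theta)=\overline{\psi(-t,\theta+\pi)}$.

\begin{lemma}\label{linearization}
With $\tau=t+i\theta$ we have $L_V\psi=\ell^{-2}\partial_{\bar\tau}(\ell^2\partial_{\bar\tau}\psi)$.
\end{lemma}

\begin{proof}
We work in $\R^4\otimes\C$ with the complex bilinear extension of the scalar product. Put $N=N_1+iN_2$ and $\kappa=\tanh t$, so that $\psi=\langle\xi,N\rangle$. The frame in the proof of Lemma~\ref{model} gives
\begin{gather*}
\langle V_\tau,V_{\bar\tau}\rangle=\tfrac12\ell^2,\qquad V_{\tau\bar\tau}=-N_1,\\
V_{\bar\tau\bar\tau}=\kappa V_{\bar\tau}+N,\qquad N_{\bar\tau}=-\kappa N+2\ell^{-2}V_{\bar\tau}.
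\end{gather*}
Writing $\psi'=\psi_{\bar\tau}+\kappa\psi$ we deduce
\[
\langle\xi_{\bar\tau},V_{\bar\tau}\rangle=-\psi,\quad
\langle\xi_{\bar\tau},N\rangle=\psi',\quad
\langle\xi_{\bar\tau\bar\tau},N\rangle=\psi'_{\bar\tau}+\kappa\psi'+2\ell^{-2}\psi.
\]
For $F=V+\lambda\xi$ let $Z_\lambda=\frac12(\partial_t+iJ_\lambda\partial_t)$, and let $N_\lambda$ be formed like $N$ from an oriented orthonormal normal frame. Then
\[
\langle a_\delta(F),N_\lambda\rangle=\langle d^2F(Z_\lambda,Z_\lambda),N_\lambda\rangle.
\]
The vectors $dF(Z_\lambda)$ and $N_\lambda$ are null and orthogonal. Differentiating these relations at $\lambda=0$ gives $\dot Z\equiv2\ell^{-2}\psi\,\partial_\tau$ modulo $\partial_{\bar\tau}$, as well as $\langle\dot N,N\rangle=0$ and $\langle\dot N,V_{\bar\tau}\rangle=-\psi'$. Since $\langle V_{\bar\tau\bar\tau},N\rangle=0$, we get
\begin{align*}
\langle L_V\xi,N\rangle&=\langle\xi_{\bar\tau\bar\tau},N\rangle+4\ell^{-2}\psi\langle V_{\tau\bar\tau},N\rangle+\langle V_{\bar\tau\bar\tau},\dot N\rangle\\
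&=\psi'_{\bar\tau}-2\ell^{-2}\psi=\psi_{\bar\tau\bar\tau}+\kappa\psi_{\bar\tau}.
\end{align*}
The last step uses $\kappa_{\bar\tau}=2\ell^{-2}$. As $\kappa=(\log\ell^2)_{\bar\tau}$, this is the claim.
\end{proof}

From now on $\alpha=\frac1{100}$, and $\|\cdot\|_{j,\alpha}$ denotes the $C^{j,\alpha}$ norm. On $\M$ it is taken with respect to the flat metric of the cylinder.

\begin{proposition}\label{inverse}
For $T\geq3$ there is a linear operator $G_T$ on $C^{0,\alpha}$ normal fields over $\M_T$ with $L_VG_Tq=q$ and
\[
\|G_Tq\|_{2,\alpha}\leq CT^2\|q\|_{0,\alpha},\qquad\|G_Tq\|_{C^0}\leq CT^2\|q\|_{C^0}.
\]
The constant $C$ does not depend on $T$.
\end{proposition}

\begin{proof}
Let $\mathcal C$ be convolution on the cylinder with $\frac1{2\pi}\coth\frac\tau2$. This kernel is a fundamental solution of $\partial_{\bar\tau}$, and it is bounded away from its pole. On functions supported in $\{|t|\leq T+1\}$ the operator $\mathcal C$ therefore has norm at most $CT$ from $C^0$ to $C^0$. By interior Schauder estimates the same holds from $C^{j,\alpha}$ to $C^{j+1,\alpha}$ for $j=0,1$.

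Extend $q$ by $q(\pm(T+\lambda),\theta)=\max\{1-\lambda,0\}\,q(\pm T,\theta)$ for $\lambda>0$, and put
\[
q_1=\ell^{-2}\big(e^{2\tau}\mathcal C(e^{-2i\theta}q)+2\,\mathcal Cq+e^{-2\tau}\mathcal C(e^{2i\theta}q)\big).
\]
Since $\ell^2=e^{2t}+2+e^{-2t}$, we have $\partial_{\bar\tau}(\ell^2q_1)=\ell^2q$. The functions $\ell^{-2}$ and $\ell^{-2}e^{\pm2\tau}$ are bounded with all their derivatives, so $\|q_1\|_{1,\alpha}\leq CT\|q\|_{0,\alpha}$. Cut off $q_1$ between $|t|=T$ and $|t|=T+1$ and apply $\mathcal C$ again. The result $\psi$ solves $L_V\psi=q$ for $|t|\leq T$ and satisfies both estimates. As $L_V$ commutes with $*$, we can take $G_Tq=\frac12(\psi+\psi^*)$.
\end{proof}

The band will be attached to a slightly curved disc $\iota+u$ in a slightly curved metric $\gamma$. Here $u$ is a $\C^2$-valued function of $\zeta$. We put
\[
\B(\gamma,u,\xi)=\big(a_\gamma(V+u+\xi)-a_\gamma(\iota+u)\big)^\perp,
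\]
where $\perp$ is the euclidean projection onto the normal plane of $V$. In the second term we compute $A^+_\gamma(\iota+u)$ on the $\zeta$-plane and evaluate it on $(\partial_t\zeta,\partial_t\zeta)$. So this term is also defined at $t=0$.

\begin{lemma}\label{inner}
There are $\varepsilon_0>0$ and $C$, independent of $T\geq3$, with the following property. Put $\gamma_\rho(y)=\gamma(\rho y)$ and $u_\rho(\zeta)=u(\rho\zeta)/\rho$. Assume that, on the balls of radius $10$ about the origin,
\begin{equation}\label{scaled}
\|\gamma_\rho-\delta\|_{C^4}+\|u_\rho\|_{2,\alpha}\leq\varepsilon\leq\varepsilon_0\qquad\text{for all }\rho\in[1,\ell(T)].
\end{equation}
Then every normal field $\xi$ on $\M_T$ with $\|\xi\|_{2,\alpha}\leq\varepsilon_0$ satisfies
\[
\|\B(\gamma,u,\xi)-L_V\xi\|_{0,\alpha}\leq C\big(\varepsilon+\|\xi\|_{2,\alpha}^2\big).
\]
\end{lemma}

\begin{proof}
On the compact set $\M_2$ the estimate follows from Taylor's theorem, from \eqref{scaled} with $\rho=1$, and from $A^+_\delta(V)=A^+_\delta(\iota)=0$.

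Now consider a strip $t_0-1\leq t\leq t_0$ with $2\leq t_0\leq T$, and put $\rho=\ell(t_0)$. On this strip the maps $(\iota+\lambda v)/\rho$, $0\leq\lambda\leq1$, have bounded derivatives of all orders. Their differentials are bounded from below, and all these bounds are independent of $t_0$. For $\lambda,\mu\in[0,1]$ define
\[
\Phi(\lambda,\mu)=a_{\delta+\mu(\gamma_\rho-\delta)}\Big(\frac{\iota+\mu u+\lambda(v+\xi)}{\rho}\Big).
\]
By scaling, $\B(\gamma,u,\xi)=\rho\,(\Phi(1,1)-\Phi(0,1))^\perp$. We apply the chain rule to property (3). Each term of $\partial_\lambda\partial_\mu\Phi$ contains a factor from $u/\rho$ or $\gamma_\rho-\delta$ and a factor from $(v+\xi)/\rho$, possibly differentiated. The other factors are bounded. Hence, in $C^{0,\alpha}$,
\[
\Phi(1,1)-\Phi(0,1)=\Phi(1,0)-\Phi(0,0)+O(\varepsilon/\rho).
\]
Finally $\Phi(0,0)=0$, and Taylor's theorem at $V/\rho$ gives $\Phi(1,0)=\rho^{-1}L_V\xi+O(\rho^{-2}\|\xi\|_{2,\alpha}^2)$. Multiplying by $\rho$ proves the estimate on the strip.
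\end{proof}

We close this section by describing the connected sum. Fix a smooth radial function $\beta:\C\to[0,1]$ with $\beta=1$ for $|z|\leq\frac18$ and $\beta=0$ for $|z|\geq\frac14$. For $c\in\C\setminus\{0\}$ and $h>0$ consider the closure in $\mathbb S^4$ of the graph
\begin{equation}\label{crosscap}
w=c\,\beta(z/h)\,\bar z/z.
\end{equation}
It agrees with the plane $w=0$ outside a ball. Moving $\beta$ linearly to $1$ gives a $C^1$ isotopy to a similar copy of $V(\M)\cup\{\infty\}$, so this surface is isotopic to $P$. Thus, if $\Sigma=\{w=0\}$ in a positively oriented chart of $X$, replacing a disc of $\Sigma$ by \eqref{crosscap} with small $c$ and $h$ produces $\Sigma\sharp P$. We have
\begin{equation}\label{topology}
\chi(\Sigma\sharp nP)=\chi(\Sigma)-n,\qquad e(\Sigma\sharp nP)=e(\Sigma)+2n.
\end{equation}

\section{The linear problem on a surface with many small cross-caps}\label{S3}

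Let $\Sigma\subset X$ be as in Theorem~\ref{main}. We identify a neighborhood of $\Sigma$ with a neighborhood of the zero section of the normal bundle $\nu$ by the exponential map. A small section $\phi$ of $\nu$ then defines an embedding $F_\phi:\Sigma\to X$.

Let $z$ be a local isothermal coordinate on $\Sigma$ with metric $e^{2\omega}|dz|^2$. Let $w$ be the fiber coordinate of $\nu$ in a frame $e^\omega N_1,e^\omega N_2$ such that $(z,w)$ is positively oriented. We call $(z,w)$ an \emph{adapted chart}. In such a chart $F_\phi(z)=(z,\phi(z))$, and $e^{-2\omega}g=\delta$ along $w=0$. The sections of $\E=\E_{F_0}$ have the form $(0,q\,d\bar z^2)$, and we identify them with the complex functions $q$.

The vertical projection of the normal connection is, in an adapted chart, a complex valued one-form $\vartheta$ that equals $dw$ along $w=0$. For a map $F$ into the chart that is $C^1$-close to $F_0$, let $\A(F)$ be the coefficient of $d\bar z^2$ in $\vartheta\circ A^+(F)$. By property (3),
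\begin{equation}\label{quasilinear}
\A(F)=a^{jk}(F,dF)\,\partial_j\partial_kF+a^0(F,dF)
\end{equation}
with smooth coefficients. The definition of $A^+$ gives
\begin{equation}\label{symbol}
a^{jk}(F_0,dF_0)\,\partial_j\partial_kY=\partial_{\bar z}^2Y_2\qquad\text{for }Y=(Y_1,Y_2).
\end{equation}
The fiber of $\E_F$ depends smoothly on $F$ and $dF$. So we have pointwise
\begin{equation}\label{comparison}
A^+(F)=\big(0,\A(F)\,d\bar z^2\big)+O\big(\|F-F_0\|_{C^1}|\A(F)|\big).
\end{equation}
In particular, $\A(F)=0$ if and only if $F$ is twistor holomorphic.

For $F=F_\phi$ the definition is independent of the chart and yields a section $\A(F_\phi)$ of $\E$. Let $L:\Gamma(\nu)\to\Gamma(\E)$ be the linearization of $\phi\mapsto\A(F_\phi)$ at $0$. If $\|\phi\|_{1,\alpha}$ is small, \eqref{quasilinear} implies
\begin{equation}\label{quadratic}
\|\A(F_\phi)-\A(F_0)-L\phi\|_{0,\alpha}\leq C\|\phi\|_{1,\alpha}\|\phi\|_{2,\alpha}.
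\end{equation}
By \eqref{symbol} the operator $L$ is elliptic. Let $\Pi$ be the $L^2$ projection onto the finite-dimensional space $\ker L^*$, which consists of smooth sections. There is a Green operator $G$ with $LG=1-\Pi$ that is bounded from $C^{0,\alpha}$ to $C^{2,\alpha}$ and from $H^{-2}$ to $L^2$.

We now choose the positions of the cross-caps. Fix a smooth triangulation of $\Sigma$ and, for each closed triangle, an adapted chart defined near it. In each chart consider the squares of the grid $h\Z^2$ that lie in the interior of the triangle. Their total number differs from $C_0h^{-2}$ by at most $C_1h^{-1}$, with fixed $C_0,C_1>0$. Given a large integer $n$, define $h>0$ by
\[
C_0h^{-2}-C_1h^{-1}=n.
\]
After discarding at most $2C_1h^{-1}$ squares we are left with exactly $n$ squares $Q_1,\dots,Q_n$, with centers $p_1,\dots,p_n$. They cover $\Sigma$ up to area $O(h)$. Give $Q_k$ the sign $\varsigma_k=\pm1$ according to the parity of its column. All but $O(h^{-1})$ of the squares can be grouped into adjacent pairs of opposite signs. From now on constants are independent of $h$ and $k$, and $h$ is small.

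Let $\sigma=\partial_{\bar z}^2(\beta\,\bar z/z)$ on $\C\setminus\{0\}$. This smooth function is supported in $\frac18\leq|z|\leq\frac14$. As distributions on $\C$ we have $\partial_{\bar z}^2(\beta\,\bar z/z)=\pi\delta_0+\sigma$, so $\int\sigma\,dx\,dy=-\pi$. We regard
\[
\sigma_k(z)=\sigma\big((z-p_k)/h\big)
\]
as a section of $\E$ supported in $Q_k$.

The next proposition says that the sources $\sigma_k$ absorb a given right-hand side, up to a displacement that is small in $C^{1,\alpha}$. The signs $\varsigma_k$ keep all coefficients away from zero, so that no cross-cap degenerates.

\begin{proposition}\label{outer}
For every $M>0$ there is $\Lambda\geq1$ such that the following holds for small $h$. To each section $q$ of $\E$ with $\|q\|_{0,\alpha}\leq M$ one can assign a section $\phi$ of $\nu$ and $c\in\C^n$ with
\[
L\phi+\sum_kc_k\sigma_k=q
\]
and
\begin{equation}\label{bounds}
\|\phi\|_{2,\alpha}\leq h^{-2\alpha},\qquad\|\phi\|_{1,\alpha}\leq h^{10\alpha},\qquad|c_k-2\Lambda\varsigma_k|\leq\Lambda.
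\end{equation}
The map $q\mapsto(\phi,c)$ is continuous from $C^0$ to $L^2\times\C^n$.
\end{proposition}

\begin{proof}
Put
\[
m_k(q)=-\frac1{\pi h^2}\int_{Q_k}q\,dx\,dy,\quad
\mathcal Rq=q-\sum_km_k(q)\sigma_k,\quad
b=\sum_k\varsigma_k\sigma_k.
\]
Then $|m_k(q)|\leq C\|q\|_{C^0}$, and $\mathcal Rq$ has integral zero over each $Q_k$. Likewise $b$ is bounded and has integral zero over each pair of squares. Since $H^2\subset C^{0,1/2}$, a test section of $H^2$ norm one is bounded and oscillates by at most $Ch^{1/2}$ on a square or a pair. The remaining set has area $O(h)$. Hence
\begin{equation}\label{weak}
\|\mathcal Rq\|_{H^{-2}}\leq Ch^{1/2}\|q\|_{C^0},\qquad\|b\|_{H^{-2}}\leq Ch^{1/2}.
\end{equation}

Choose $\Lambda\geq1$ such that $|m_k|\leq\Lambda$ on all sections of $C^0$ norm at most $M+1$. By \eqref{weak} the operator $\Pi\mathcal R$ on $\ker L^*$ has norm $O(h^{1/2})$. So there is a unique $\eta\in\ker L^*$ with
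\[
\eta-\Pi\mathcal R\eta=\Pi(\mathcal Rq-2\Lambda b),
\]
and $\|\eta\|_{C^0}\leq Ch^{1/2}\leq1$. Define $c_k=m_k(q+\eta)+2\Lambda\varsigma_k$. These numbers satisfy \eqref{bounds}. The section
\[
q'=q-\sum_kc_k\sigma_k=\mathcal R(q+\eta)-\eta-2\Lambda b
\]
has $\Pi q'=0$. The first expression shows that $\|q'\|_{0,\alpha}\leq Ch^{-\alpha}$, the second that $\|q'\|_{H^{-2}}\leq Ch^{1/2}$. Thus $\phi=Gq'$ solves $L\phi=q'$ with
\[
\|\phi\|_{2,\alpha}\leq Ch^{-\alpha},\qquad\|\phi\|_{L^2}\leq Ch^{1/2}.
\]
Interpolation on discs of small radius $\lambda$ gives
\[
\|\phi\|_{1,\alpha}\leq C\big(\lambda\|\phi\|_{2,\alpha}+\lambda^{-2-\alpha}\|\phi\|_{L^2}\big).
\]
With $\lambda=h^{1/8}$ we get $\|\phi\|_{1,\alpha}\leq Ch^{1/8-\alpha}$. Since $\frac18-\alpha>10\alpha$, \eqref{bounds} holds for small $h$. Continuity is clear from the construction.
\end{proof}

\section{Twistor holomorphic embeddings isotopic to $\Sigma\sharp nP$}\label{S4}

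Let $\Lambda$ be given by Proposition~\ref{outer} for $M=\|\A(F_0)\|_{0,\alpha}+1$. Define $T$ by $2\sinh T=1/h$. Let $\K$ be the set of all tuples $(\phi,c,\xi_1,\dots,\xi_n)$ such that $(\phi,c)$ satisfies \eqref{bounds} and each $\xi_k$ is a normal field along $V$ on $\M_T$ with
\[
\|\xi_k\|_{2,\alpha}\leq h^{8\alpha}.
\]
The set $\K$ is convex. It is compact when $\phi$ and the $\xi_k$ carry the $C^2$ topology.

An element of $\K$ determines a surface as follows. Put $r_k=h^2|c_k|$ and
\[
\Theta_k(y_1,y_2)=(r_ky_1,\,h^2c_ky_2).
\]
This is an orientation preserving similarity of $\C^2$ with factor $r_k\in[\Lambda h^2,3\Lambda h^2]$. Let $\hat\Sigma$ be the real blow-up of $\Sigma$ at $p_1,\dots,p_n$. Functions on $\Sigma$ are regarded as functions on $\hat\Sigma$. Through
\[
z=p_k+r_k\zeta
\]
we identify the part $\{|z-p_k|\leq h/2\}$ of $\hat\Sigma$ with a part of $\M_T$. Let
\[
\beta_k=\beta\big((z-p_k)/h\big),\qquad\tilde\beta_k=1-\beta\big(2(z-p_k)/h\big).
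\]
Define $F:\hat\Sigma\to X$ by $F=F_\phi$ away from the squares and, in the chart of $Q_k$, by
\begin{equation}\label{ansatz}
F=F_\phi+Y_k,\qquad Y_k=\beta_k\,\Theta_k(v+\xi_k).
\end{equation}

We split the equation $A^+(F)=0$ in two. On $\Sigma$ we require
\begin{equation}\label{eqouter}
\A(F_\phi)+\sum_kS_k=0,\qquad S_k=\tilde\beta_k\big(\A(F_\phi+Y_k)-\A(F_\phi)\big).
\end{equation}
Here $S_k$ is a section of $\E$ supported in $h/16\leq|z-p_k|\leq h/4$.

For the second equation we use the coordinates $y\mapsto F_\phi(p_k)+\Theta_ky$ on $X$. Let $\gamma_k$ be the metric $r_k^{-2}e^{-2\omega}g$ in these coordinates, and put
\[
u_k(\zeta)=\Theta_k^{-1}\big(0,\phi(p_k+r_k\zeta)-\phi(p_k)\big).
\]
Then $F_\phi$ becomes $\iota+u_k$, and $F$ becomes $V+u_k+\xi_k$ where $\beta_k=1$. On $\M_T$ we require
\begin{equation}\label{eqinner}
\B(\gamma_k,u_k,\xi_k)=0,\qquad k=1,\dots,n.
\end{equation}

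\begin{lemma}\label{estimates}
Every element of $\K$ satisfies
\begin{align}
\|\B(\gamma_k,u_k,\xi_k)-L_V\xi_k\|_{0,\alpha}&\leq Ch^{10\alpha},\label{est1}\\
\Big\|\A(F_\phi)-\A(F_0)-L\phi+\sum_k(S_k-c_k\sigma_k)\Big\|_{0,\alpha}&\leq Ch^{7\alpha}.\label{est2}
\end{align}
\end{lemma}

\begin{proof}
For $1\leq\rho\leq\ell(T)$ we have $r_k\rho\leq Ch$. Recall that $e^{-2\omega}g=\delta$ along $w=0$. On the balls of radius $10$ this gives
\begin{align*}
\|(\gamma_k)_\rho-\delta\|_{C^4}&\leq C\big(|\phi(p_k)|+h\big),\\
\|(u_k)_\rho\|_{2,\alpha}&\leq C\big(\|\phi\|_{C^1}+h\|\phi\|_{2,\alpha}\big).
\end{align*}
So \eqref{scaled} holds with $\varepsilon=Ch^{10\alpha}$, and Lemma~\ref{inner} yields \eqref{est1}.

On the annulus $h/16\leq|z-p_k|\leq h/2$ the functions $t$ and $\theta$ have bounded derivatives of all orders with respect to $(z-p_k)/h$. In the coordinate $z$ we therefore have, on this annulus,
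\[
\|Y_k\|_{1,\alpha}\leq Ch^{1-\alpha},\qquad\|Y_k\|_{2,\alpha}\leq Ch^{-\alpha},\qquad\|\beta_k\Theta_k\xi_k\|_{2,\alpha}\leq Ch^{7\alpha}.
\]
Thus the coefficients of \eqref{quasilinear} at $F$ differ in $C^{0,\alpha}$ by $O(h^{1-\alpha})$ from those at $F_\phi$, and by $O(h^{10\alpha})$ from those at $F_0$. With \eqref{symbol} we obtain, in $C^{0,\alpha}$,
\[
\A(F)-\A(F_\phi)=\partial_{\bar z}^2(Y_k)_2+O(h^{9\alpha})+O(h^{1-3\alpha}).
\]
The second component of $\beta_k\Theta_kv$ is $h^2c_k\beta_k\,\overline{(z-p_k)}/(z-p_k)$. Hence $\partial_{\bar z}^2(Y_k)_2=c_k\sigma_k+O(h^{7\alpha})$. The same computation in $C^0$ bounds the total error by $Ch^{8\alpha}$. Since $\|\tilde\beta_k\|_{0,\alpha}\leq Ch^{-\alpha}$ and $\tilde\beta_k\sigma_k=\sigma_k$, it follows that $\|S_k-c_k\sigma_k\|_{0,\alpha}\leq Ch^{7\alpha}$. These sections have disjoint supports, so their sum obeys a bound of the same order. Together with \eqref{quadratic} and \eqref{bounds} this gives \eqref{est2}.
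\end{proof}

\begin{proposition}\label{fixedpoint}
For small $h$ there is an element of $\K$ that solves \eqref{eqouter} and \eqref{eqinner}.
\end{proposition}

\begin{proof}
Given $(\phi,c,\xi)\in\K$, put
\begin{align*}
q&=L\phi+\sum_kc_k\sigma_k-\A(F_\phi)-\sum_kS_k,\\
\xi_k'&=G_T\big(L_V\xi_k-\B(\gamma_k,u_k,\xi_k)\big).
\end{align*}
By \eqref{est2} we have $\|q\|_{0,\alpha}\leq M$. Let $(\phi',c')$ be the pair assigned to $q$ by Proposition~\ref{outer}. By \eqref{est1} and Proposition~\ref{inverse},
\[
\|\xi_k'\|_{2,\alpha}\leq C|\log h|^2h^{10\alpha}\leq h^{8\alpha}.
\]
So $(\phi,c,\xi)\mapsto(\phi',c',\xi')$ maps $\K$ into itself.

If a sequence converges in $\K$, then the sections $q$ and the arguments of $G_T$ converge uniformly. Hence $\phi'$ converges in $L^2$, $c'$ in $\C^n$ and $\xi'$ in $C^0$, in each case to the image of the limit. As $\K$ is compact, they converge in $\K$. Thus the map is continuous, and Schauder's theorem provides a fixed point. At a fixed point we have $L\phi+\sum c_k\sigma_k=q$ and $L_V\xi_k=L_V\xi_k-\B(\gamma_k,u_k,\xi_k)$. These are the two equations.
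\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $n$ be large, so that $h$ is small. Let $F$ be the map \eqref{ansatz} belonging to the solution from Proposition~\ref{fixedpoint}. Below, $o(1)$ refers to $h\to0$ and is uniform in $k$.

\smallskip
\emph{Claim 1: $F$ is an embedding, and its image is isotopic to $\Sigma\sharp nP$.}

For $\mu\in[0,1]$ define $F^\mu$ by \eqref{ansatz} with $\mu\phi$ and $\mu\xi_k$ in place of $\phi$ and $\xi_k$. On $\{|z-p_k|\leq h/2\}$ we have
\[
\Theta_k^{-1}\big(F^\mu-F_{\mu\phi}(p_k)\big)=V+\mu u_k+\mu\beta_k\xi_k+(\beta_k-1)v.
\]
We measure differentials in the metric of the cylinder. Then $|du_k|\leq Ch^{10\alpha}\ell$ and $|d(\beta_k\xi_k)|\leq Ch^{8\alpha}$. The last term has bounded differential and is supported where $\ell\geq1/(Ch)$. So the map differs from $V$ by a term with differential $o(1)\ell$. By Lemma~\ref{embedding}, $F^\mu$ embeds each of these regions.

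Outside the regions $\{|z-p_k|\leq h/4\}$ the map $F^\mu$ is a section of $\nu$. Inside them it moves the base point by $O(h^2)$, so the image of the $k$-th region lies over $\{|z-p_k|<h/3\}$. Consequently, two distinct points with the same image would lie in the same region $\{|z-p_k|\leq h/2\}$, which is impossible. Hence all $F^\mu$ are embeddings. By \eqref{crosscap} the image of $F^0$ is $\Sigma\sharp nP$.

\smallskip
\emph{Claim 2: $A^+(F)=0$.}

Outside the regions $\{|z-p_k|<h/8\}$, equation \eqref{eqouter} says that $\A(F)=0$. The claim follows there from \eqref{comparison}.

On $\{|z-p_k|\leq h/16\}$, equation \eqref{eqouter} says that $F_\phi$ is twistor holomorphic. Then \eqref{eqinner} becomes $a_{\gamma_k}(V+u_k+\xi_k)^\perp=0$. The vector $a_{\gamma_k}(V+u_k+\xi_k)$ lies in the $\gamma_k$-normal plane of $V+u_k+\xi_k$, and this plane is $o(1)$-close to the normal plane of $V$. So the vector itself vanishes, and $A^+(F)=0$ by property (1).

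It remains to consider a point with $h/16\leq|z-p_k|\leq h/8$. Put $b_0=\A(F_\phi)$ and $b_1=\A(F)$. Here $\beta_k=1$, and the normal plane of $V$ is $o(1)$-close to $\{0\}\times\C$. Therefore \eqref{eqinner} and \eqref{comparison} give
\[
|b_1-b_0|\leq o(1)\big(|b_0|+|b_1|\big).
\]
On the other hand, \eqref{eqouter} reads $(1-\tilde\beta_k)b_0+\tilde\beta_kb_1=0$. So $0$ lies on the segment from $b_0$ to $b_1$, and $|b_1-b_0|=|b_0|+|b_1|$. We conclude that $b_0=b_1=0$.

\smallskip
\emph{Claim 3: $\Sigma_n=F(\hat\Sigma)$ is smooth and converges to $\Sigma$.}

Near any of its points, $\Sigma_n$ is a $C^{2,\alpha}$ graph over its tangent plane in normal coordinates. As in \eqref{quasilinear} and \eqref{symbol}, the equation $A^+=0$ is then a quasilinear system with smooth coefficients whose principal part at that point is $\partial_{\bar z}^2$. Interior regularity for elliptic systems \cite{DN} shows that $\Sigma_n$ is smooth. The isotopy of Claim~1 consists of $C^2$ embeddings and joins two smooth surfaces, so it can be smoothed.

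The map $F$ is uniformly $o(1)$-close to the projection $\hat\Sigma\to\Sigma$. Where $|z-p_k|\geq h^{3/2}$ we have $|dY_k|\leq Ch^2/|z-p_k|\leq Ch^{1/2}$ in the coordinate $z$. So outside these small discs $F$ is $o(1)$-close to $F_0$ in $C^1$. The discs and their images have total area $O(nh^3)=O(h)$. This proves both kinds of convergence.
\end{proof}

\section{Knotted and exotic Willmore minimizers in $\R^4$}\label{S5}

We prove Theorem~\ref{willmore} in a general ambient space. It is the case $X=\R^4$ of the following statement.

\begin{theorem}
In the situation of Theorem~\ref{main} let $n\geq n_0$. Every immersion $F$ of the surface $\Sigma\sharp nP$ into $X$ with Euler normal number $e(\Sigma)+2n$ satisfies
\[
\W^+(F)\geq\W^+(\Sigma_n)=2\pi\big(\chi(\Sigma)+e(\Sigma)+n\big).
\]
In particular, $\Sigma_n$ minimizes $\W^+$ in its isotopy class and in its regular homotopy class.
\end{theorem}

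\begin{proof}
Combine Theorem~\ref{main}, Proposition~\ref{wintgen} and \eqref{topology}. The Euler normal number is invariant under regular homotopy.
\end{proof}

\begin{remark}
If $g$ is conformally flat, for example hyperbolic, then $R^X(E_1,E_2,N_2,N_1)=0$ and $\W^+$ is the usual conformal Willmore energy. So every closed connected embedded surface in such a manifold is a varifold limit of embedded Willmore surfaces that minimize in their regular homotopy classes. Reversing the orientation of $X$ gives all our results for the mirror image of $P$ as well.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{knotted}]
The group $\pi_1(\mathbb S^4\setminus P)=\Z_2$ is generated by a meridian. By van Kampen's theorem, the group of $\Sigma\sharp nP$ for $n\geq1$ is the group of $\Sigma$ modulo the square of a meridian. In both parts we apply Theorem~\ref{willmore} to $m$ surfaces and take $n$ large enough for all of them.

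(1) For odd $j\geq3$ let $\Sigma$ be the two-sphere obtained by spinning the $(2,j)$ torus knot. Its group is generated by two meridians $a,b$ with the relation $aba\cdots=bab\cdots$, with $j$ letters on each side. So the group of $\Sigma\sharp pP$ is dihedral of order $2j$. This surface has genus $p$ and $e=2p$. Now choose $m$ different values of $j$.

(2) For odd $j\geq3$, Finashin, Kreck and Viro \cite{FKV} constructed a smooth surface $\Sigma^j\subset\mathbb S^4$ of non-orientable genus $10$, with $e=16$ and group $\Z_2$, whose double branched cover is the Dolgachev surface $E(1)_{2,j}$. The surface $\Sigma^j\sharp nP$ has genus $p=10+n$, Euler normal number $2p-4$ and group $\Z_2$. By \cite[Theorem~A]{COP}, a surface in $\mathbb S^4$ of non-orientable genus $p$ with group $\Z_2$ and $|e|\neq2p$ is topologically unknotted.

The double cover branched along $P$ is $\overline{\C P^2}$. So the double cover branched along $\Sigma^j\sharp nP$ is $E(1)_{2,j}$ blown up $n$ times. By the canonical bundle formula its $k$-th plurigenus is $(\frac12-\frac1j)k+O(1)$. The plurigenera of algebraic surfaces are invariant under orientation preserving diffeomorphisms \cite{FM}. Hence different values of $j$ give surfaces that are not smoothly isotopic.
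\end{proof}

Finally we explain why $n_0$ has to depend on the knot type. The following estimate is the classical count of critical points of height functions, compare \cite{LR}.

\begin{proposition}\label{rank}
For a closed embedded surface $\Sigma\subset\R^4$, the group $\pi_1(\R^4\setminus\Sigma)$ is generated by at most $\W(\Sigma)/4\pi$ meridians.
\end{proposition}

\begin{proof}
For almost every $a\in\mathbb S^3$ the height function $\langle a,\cdot\rangle$ is a Morse function on $\Sigma$. Its local minima are the points where $a$ is normal and $\langle A,a\rangle$ is positive definite. At such a point $\langle H,a\rangle>0$, and the Gauss map of the unit normal bundle has Jacobian $\det\langle A,a\rangle\leq\frac14\langle H,a\rangle^2$. The integral of this bound over the half circle $\langle H,a\rangle>0$ is $\frac\pi8|H|^2$. As $\mathbb S^3$ has volume $2\pi^2$, the average number of local minima is at most $\W(\Sigma)/4\pi$. The group is generated by one meridian for each local minimum \cite[Section~6.2]{GS}.
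\end{proof}

\begin{remark}
Let $\Sigma$ be the connected sum of $k$ spun trefoils, so $\chi=2$ and $e=0$. The group of $\Sigma\sharp nP$ maps onto $\Z_3^k\rtimes\Z_2$, with meridians going to reflections. At least $k+1$ reflections are needed to generate this group. A twistor holomorphic representative therefore requires $2\pi(2+n)\geq4\pi(k+1)$, that is, $n\geq2k$.
\end{remark}

\end{document}
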